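\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}

\title{Groups of prescribed F\o lner function and return probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{notn}[thm]{Notation}
\newtheorem{qu}[thm]{Question}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Wr}{Wr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\maketitle

\begin{abstract}
For a finitely generated amenable group $\Gamma$ and $p\geq 1$, let $\F_{\Gamma,p}(n)$ be the least size of the support of a unit vector in $\ell^p(\Gamma)$ whose gradient has norm at most $1/n$. For $p=1$ this is the F\o lner function, and for $p=2$ it governs the return probability of simple random walk. We disprove the conjecture that the growth type of $\F_{\Gamma,p}$ is independent of $p$. In fact, on any bounded range of $p$, every sufficiently fast-growing family of functions which obeys the Cheeger inequalities is realized by a single residually finite elementary amenable group. For instance, for $\alpha\geq 6$ a group with F\o lner function $\exp(n^\alpha)$ can have return probability $\exp(-n^\gamma)$ if and only if $\alpha/(\alpha+2)\leq\gamma\leq\alpha/(\alpha+1)$.
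\end{abstract}

\section{Introduction}

Let $\Gamma$ be a group with a finite generating set $S$, and let $1\leq p<\infty$. The \emph{$p$-energy} of a finitely supported function $u:\Gamma\to\R$ is
\[
\E_p(u)=\sum_{\gamma\in\Gamma}\sum_{t\in S}|u(\gamma t)-u(\gamma)|^p ,
\]
and the \emph{$\ell^p$-F\o lner function} of $\Gamma$ is given, for real $n\geq 1$, by
\[
\F_{\Gamma,p}(n)=\min\big\{|\supp u| : u\neq 0,\ \E_p(u)\leq n^{-p}\|u\|_p^p\big\}.
\]
It is finite for all $n$ exactly when $\Gamma$ is amenable, and it is the inverse of the \emph{$\ell^p$-isoperimetric profile}. By the coarea formula, $\F_{\Gamma,1}$ is the usual F\o lner function. The function $\F_{\Gamma,2}$ controls the probability $\rho_\Gamma(n)$ that simple random walk on $\Gamma$ is at its starting point at time $2n$.

For $p\leq p'$ one has the Cheeger inequalities
\begin{equation}\label{cheeger}
\F_{\Gamma,p}(n)\preceq\F_{\Gamma,p'}(n)\preceq\F_{\Gamma,p}(n^{p'/p})
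\end{equation}
(the symbols $\preceq$ and $\approx$ are defined in Notation \ref{equiv}). It is a long-standing problem whether, for groups, the first of these is always an equivalence. For $p=1$ and $p'=2$ this asks whether the spectral profile is always the square of the isoperimetric profile, so that return probabilities could be read off from the F\o lner function. See \cite{PSC,Cou00,BPS,SCZ} for this problem and its background, and \cite{CD} for a recent account of the conjecture that the growth type of $\F_{\Gamma,p}$ does not depend on $p$.

We show that the conjecture is false. Moreover, for functions which grow fast enough, (\ref{cheeger}) is the only restriction.

\begin{thm}[Theorem \ref{main}]\label{intro-main}
Let $p_0\geq 2$, and for $1\leq p\leq p_0$ let $f_p:[1,\infty)\to[1,\infty)$ be a nondecreasing function. Suppose there is $M\geq 2$ such that, for all $n\geq 1$ and $1\leq p\leq p'\leq p_0$,
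\begin{itemize}
\item[(i)] $f_p(n)\leq f_{p'}(n)\leq f_p(n^{p'/p})$;
\item[(ii)] $f_1(n)\geq n^{2p_0+2}$ and $f_p(Mn)\geq 2f_p(n)$.
\end{itemize}
Then some finitely generated, residually finite, elementary amenable group $\Gamma$ satisfies $\F_{\Gamma,p}\approx\exp f_p$ for every $p\in[1,p_0]$.
\end{thm}

Taking the $f_p$ to be powers of $n$, we determine how the exponent can vary with $p$.

\begin{thm}[Theorem \ref{exponents}]\label{intro-exponents}
Let $p_0\geq 2$ and $\alpha:[1,p_0]\to[2p_0+2,\infty)$. There is a finitely generated group $\Gamma$ with $\F_{\Gamma,p}(n)\approx\exp(n^{\alpha(p)})$ for all $p\in[1,p_0]$ if and only if $\alpha(p)$ is nondecreasing and $\alpha(p)/p$ is nonincreasing.
\end{thm}

\begin{thm}[Theorem \ref{return}]\label{intro-return}
Let $\alpha\geq 6$ and $\gamma>0$. There is a finitely generated group $\Gamma$ with $\F_{\Gamma,1}(n)\approx\exp(n^\alpha)$ and $-\log\rho_\Gamma(n)\approx n^\gamma$ if and only if
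\[
\frac{\alpha}{\alpha+2}\leq\gamma\leq\frac{\alpha}{\alpha+1}.
\]
\end{thm}

Thus the F\o lner function does not determine the return probability, and the return probability does not determine the F\o lner function.

Our groups are modelled on the \emph{sparse wreath products} which Bradford and Willis \cite{BW} used to prescribe lawlessness growth. They work in $\Delta\Wr\Z$, where $\Delta$ is a direct sum of finite groups, and place two generators for each finite group at distant points in the supports of two functions $\hat g,\hat h:\Z\to\Delta$. Short words cannot bring these generators together, so each finite group is switched on at a scale which can be chosen in advance. The use of sparse supports goes back to \cite{NN}, and similar delays appear in the diagonal products of \cite{BZ,EZ}.

A delay of length $m$ lets a test function avoid a large finite group at the price of a relative gradient $1/m$, whatever the value of $p$. We add a second way of avoiding the group. Our finite groups are built from a cyclic chain of $2N$ root subgroups, and collapse to something much smaller if one link of the chain is left out. To leave out a link, a test function need only vanish on a subset of $\Z^d$ of density $1/N$. When $d>p$ the price of this is $N^{-1/p}$. The finite group is therefore switched on at the scale $\max(m,N^{1/p})$, and varying $m$ and $N$ independently gives Theorem \ref{intro-main}.

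The functions $\F_{\Gamma,p}$ have been computed for polycyclic groups and other solvable groups \cite{PSC,Tes}, for wreath products \cite{Ers,SCZ} and for groups related to them \cite{CD}. To our knowledge, no dependence on $p$ has been found in any example. Erschler and Zheng \cite{EZ} realized a very wide class of functions as $\F_{\Gamma,1}$. The closest earlier result to ours is due to Brieussel and Zheng \cite{BZ}, who prescribe one function, common to all $p\in[1,2]$. We quote the case of powers.

\begin{thm}[Brieussel--Zheng]
For every $\alpha\geq 1$ there is a finitely generated group $\Gamma$ with $\F_{\Gamma,p}(n)\approx\exp(n^\alpha)$ for all $p\in[1,2]$, and $-\log\rho_\Gamma(n)\approx n^{\alpha/(\alpha+2)}$.
\end{thm}

This is the left endpoint in Theorem \ref{intro-return}. We have not optimized the bound $\alpha\geq 6$, but our construction does need room, and it leaves the smallest exponents untouched.

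\begin{qu}
Does $\F_{\Gamma,1}(n)\approx\exp(n)$ imply $\F_{\Gamma,2}(n)\approx\exp(n)$?
\end{qu}

\section{Preliminaries}

\begin{notn}\label{equiv}
Given nondecreasing functions $F_1$ and $F_2$, the relation $F_1\preceq F_2$ means that $F_1(n)\leq KF_2(Kn)$ for some integer $K$ and all $n\geq 1$. If also $F_2\preceq F_1$, we write $F_1\approx F_2$.
\end{notn}

Changing $S$ changes $\E_p$ by at most a constant factor, so the class of $\F_{\Gamma,p}$ depends only on $\Gamma$ and $p$. We recall the standard proof of (\ref{cheeger}).

\begin{propn}\label{mazur}
For $1\leq p\leq p'$, we have $\F_{\Gamma,p'}(n)\leq\F_{\Gamma,p}(n^{p'/p})$ and $\F_{\Gamma,p}(n)\leq\F_{\Gamma,p'}(Kn)$, where $K=2|S|p'/p$.
\end{propn}
\begin{proof}
Replacing $u$ by $|u|$ does not increase energy, so we consider only $u\geq 0$. Put $r=p'/p$. The inequality $|a^{1/r}-b^{1/r}|^{p'}\leq|a-b|^p$ gives $\E_{p'}(u^{1/r})\leq\E_p(u)$, and the first claim follows. From $|a^r-b^r|\leq r|a-b|\max(a,b)^{r-1}$ and H\"older's inequality we get
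\[
\E_p(u^r)\leq r^p\,\E_{p'}(u)^{1/r}\big(2|S|\,\|u\|_{p'}^{p'}\big)^{1-1/r},
\]
which gives the second.
\end{proof}

If $\theta:\Gamma\to G$ is a homomorphism, not necessarily surjective, we define the energy of functions on $G$ using the family $(\theta(t))_{t\in S}$.

\begin{lem}\label{push}
For each finitely supported $u:\Gamma\to\R$ there is $\bar u:G\to\R$ with $\|\bar u\|_p=\|u\|_p$, $\E_p(\bar u)\leq\E_p(u)$ and $|\supp\bar u|\leq|\supp u|$.
\end{lem}
\begin{proof}
Let $\bar u(g)$ be the $\ell^p$-norm of the restriction of $u$ to $\theta^{-1}(g)$. The bound on the energy is the triangle inequality in $\ell^p$.
\end{proof}

We use the following case of the relation between $\F_{\Gamma,2}$ and $\rho_\Gamma$.

\begin{thm}\label{heat} \textnormal{\cite{Cou96,CG}}
Let $\beta>0$. If $\F_{\Gamma,2}(n)\succeq\exp(n^\beta)$ then $-\log\rho_\Gamma(n)\succeq n^{\beta/(\beta+2)}$. If $\F_{\Gamma,2}(n)\preceq\exp(n^\beta)$ then $-\log\rho_\Gamma(n)\preceq n^{\beta/(\beta+2)}$.
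\end{thm}

For the rest of the paper we fix $p_0\geq 2$, put $d=\lfloor p_0\rfloor+1$, and let $p\in[1,p_0]$. The letters $C$ and $c$ denote positive constants which depend only on $p_0$ and may change from line to line. The standard basis of $\Z^d$ is $\varepsilon_1,\ldots,\varepsilon_d$. The inequality $d>p_0$ enters through the next Lemma, which expresses the familiar fact that a point of $\Z^d$ has positive $p$-capacity.

\begin{lem}\label{osc}
Let $T$ be a quotient group of $\Z^d$ onto which some cube $\{0,\ldots,r-1\}^d$ maps bijectively. Then for all $v:T\to\R$ and $x,x'\in T$,
\[
|v(x)|^p\leq C\Big(|v(x')|^p+\sum_{z\in T}\sum_{i=1}^d|v(z+\varepsilon_i)-v(z)|^p\Big).
\]
\end{lem}
\begin{proof}
Write $E$ for the double sum, lift $v$ to $\Z^d$, and write $v_R$ for the mean of $v$ over a cube $R$. Suppose $R$ has side $a\leq r$. Join each ordered pair of its points by changing one coordinate at a time. These paths have length at most $da$, and each edge is used by at most $Ca^{d+1}$ of them. By Jensen's inequality,
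\[
\sum_{z\in R}|v(z)-v_R|^p\leq a^{-d}\sum_{z,z'\in R}|v(z)-v(z')|^p\leq Ca^pE .
\]
Let $R_k$ be the cube of side $\min(2^k,r)$ whose lowest corner is a fixed lift of $x$. Applying the last estimate to $R_{k+1}$ and averaging over $R_k$, we get $|v_{R_k}-v_{R_{k+1}}|^p\leq C2^{k(p-d)}E$ whenever $2^k<r$. Take $p$th roots and sum the geometric series. This shows that $v(x)$ is within $CE^{1/p}$ of the mean of $v$ over $T$. The same is true of $v(x')$.
\end{proof}

\section{Periodic sparse wreath products}

\subsection{The finite groups}\label{finite}

Let $N\geq 2$ and $D\geq 1$ be integers, and let $\mathbb{F}_q$ be a finite field. Let $\widetilde W$ be the group of upper unitriangular matrices $(w_{k,l})_{k,l\in\Z}$ over $\mathbb{F}_q$ satisfying $w_{k+2N,l+2N}=w_{k,l}$. Those which vanish on the first $D$ superdiagonals form a normal subgroup. We call the quotient $W=W(N,D,q)$. It has order $q^{2ND}$.

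For $k\in\Z/2N$ and $a\in\mathbb{F}_q$, let $e_k(a)$ be the unitriangular matrix with entry $a$ at $(l,l+1)$ for all $l\equiv k \pmod{2N}$, and with zeros elsewhere off the diagonal. Each $e_k$ is an injective homomorphism from $(\mathbb{F}_q,+)$ to $W$. The images of $e_k$ and $e_l$ commute when $k$ and $l$ have the same parity. Shifting both indices by $2$ defines an automorphism $\sigma$ of $W$ with $\sigma^N=1$ and $\sigma(e_k(a))=e_{k+2}(a)$.

We need two facts about these groups. The first is also exploited in constructions of Kazhdan groups and expanders \cite{EJ,KO}.

\begin{lem}\label{collapse}
The elements $e_k(a)$ with $k\neq 0$ generate a subgroup of $W$ of order at most $q^{2N^2}$.
\end{lem}
\begin{proof}
These matrices are block diagonal, with identical unitriangular blocks of size $2N$.
\end{proof}

Consider arrays $a=(a_{r,k})$ over $\mathbb{F}_q$, where $1\leq r\leq D$, $k\in\Z/2N$ and $k\equiv r\pmod 2$. Each of the $D$ rows has $N$ entries. Call $a$ \emph{admissible} if, whenever a row has a nonzero entry, all entries of all earlier rows are nonzero. Put
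\[
\Pi(a)=B_1B_2\cdots B_D,\qquad\text{where } B_r=\prod_{k\equiv r\ (\mathrm{mod}\ 2)}e_k(a_{r,k}).
\]
The second fact is a periodic analogue of the factorization results in \cite{BFZ}.

\begin{lem}\label{inject}
Distinct admissible arrays have distinct products $\Pi(a)$ in $W$.
\end{lem}
\begin{proof}
Computed in $\widetilde W$, the matrix $w=\Pi(a)$ vanishes above the $D$th superdiagonal, so it is determined by its image in $W$. The zero array gives $w=1$. Otherwise let $r$ be the last nonzero row of $a$.

The entry $w_{k,l}$ is a sum over journeys from $k$ to $l$. At each time $t=1,\ldots,r$, a traveller at position $j$ may wait or, if $j\equiv t\pmod 2$, may move to $j+1$ and collect the factor $a_{t,j}$. Let $k$ be odd. A traveller from $k$ who has never waited is always able to move. If the first wait is at a time $t<r$, then parity forces another wait at time $t+1$. Hence
\[
w_{k,k+r-1}=\prod_{t<r}a_{t,k+t-1}\neq 0,\qquad w_{k,k+r}=w_{k,k+r-1}\,a_{r,k+r-1}.
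\]
So $r$ is the index of the highest nonzero superdiagonal of $w$, and the ratios $w_{k,k+r}/w_{k,k+r-1}$ give all the entries of row $r$. Now replace $w$ by $wB_r^{-1}$ and induct.
\end{proof}

\subsection{Construction}

Let $I$ be the set of pairs $\nu=(m,N)$ in which $m\geq 2$ is a power of $2$, $N$ is a power of $2^d$, and $m\leq N\leq m^{p_0}$. Our group will depend on a subset $J\subseteq I$ and on positive integers $(D_\nu)_{\nu\in J}$. We put $B=\Z^d\times\Z$.

Fix $\nu=(m,N)\in J$. By Bertrand's postulate there is a prime $\ell$ with $m^2<\ell<2m^2$. Let $q=\ell^d$, so that
\begin{equation}\label{qsize}
m^{2d}\leq q\leq m^{3d}.
\end{equation}
Identify the additive group of $\mathbb{F}_q$ with $(\Z/\ell)^d$, and write $a\mapsto\bar a$ for the reduction map $\Z^d\to\mathbb{F}_q$. With $s=N^{1/d}$, define
\[
\pi_N:\Z^d\to\Z/N,\qquad \pi_N(x)=x_1+sx_2+\cdots+s^{d-1}x_d .
\]
Every cube of side $s$ is mapped bijectively onto $\Z/N$. Let
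\[
L_\nu=W(N,D_\nu,q)^{\Z/2m},\qquad G_\nu=L_\nu\rtimes(\Z/N\times\Z/2m),
\]
where $(x,y)$ acts by applying $\sigma^x$ in every coordinate and moving coordinate $z$ to coordinate $z+y$. The group $B$ acts on $L_\nu$ through $\pi_N$ and reduction modulo $2m$. For $a\in\Z^d$, define $g_\nu(a),h_\nu(a)\in L_\nu$ as follows:
\begin{itemize}
\item[(i)] $g_\nu(a)$ is $e_0(\bar a)$ in coordinate $0$, and is trivial elsewhere;
\item[(ii)] $h_\nu(a)$ is $e_1(\bar a)$ in coordinate $m$, and is trivial elsewhere.
\end{itemize}
As periodic functions on $\Z$, these are supported on $2m\Z$ and $m+2m\Z$. They take the place of the sparsely supported functions of \cite{BW}, and $m$ is the shift needed to make them meet.

We include one more factor. Let $L_\infty=\bigoplus_B(\Z^d\times\Z^d)$, with $B$ acting by translation. Let $g_\infty(a)$ and $h_\infty(a)$ be the elements $(a,0)$ and $(0,a)$ of the summand indexed by $0\in B$.

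\begin{defn}\label{group}
For $a\in\Z^d$ let $\hat g(a)=(g_\nu(a))_\nu$ and $\hat h(a)=(h_\nu(a))_\nu$, where $\nu$ runs over $J\cup\{\infty\}$. The \emph{periodic sparse wreath product} with data $J$ and $(D_\nu)$ is
\[
\Gamma=\langle S\rangle\leq\Big(\prod_{\nu\in J\cup\{\infty\}}L_\nu\Big)\rtimes B,
\]
where $S$ consists of the standard basis of $B$ and the elements $\hat g(\varepsilon_i),\hat h(\varepsilon_i)$ for $1\leq i\leq d$.
\end{defn}

There are natural homomorphisms $\Gamma\to G_\nu$ for $\nu\in J$. For $b=(x,y)\in B$, write $\hat g_b(a)=b\hat g(a)b^{-1}$ and $\hat h_b(a)=b\hat h(a)b^{-1}$. In $L_\nu$ these elements become
\begin{equation}\label{images}
e_{2\pi_N(x)}(\bar a)\text{ in coordinate }y,\qquad e_{2\pi_N(x)+1}(\bar a)\text{ in coordinate }y+m,
\end{equation}
respectively. For $X\subseteq B$, let $\Lambda_X$ be the subgroup generated by all $\hat g_b(\varepsilon_i)$ and $\hat h_b(\varepsilon_i)$ with $b\in X$. These generators map to a basis of a free abelian subgroup of $L_\infty$. Hence the kernel of $\Lambda_X\to L_\infty$ is $[\Lambda_X,\Lambda_X]$.

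\begin{lem}\label{delay}
Suppose the last coordinates of any two points of $X$ differ by at most $n$. If $\nu=(m,N)\in J$ and $m>n$, then $[\Lambda_X,\Lambda_X]$ has trivial image in $L_\nu$.
\end{lem}
\begin{proof}
If $|y-y'|\leq n$ then $y\not\equiv y'+m\pmod{2m}$. By (\ref{images}), the generators of $\Lambda_X$ which affect a given coordinate of $L_\nu$ do so through matrices $e_k(\bar a)$ whose indices $k$ all have the same parity. So the image of $\Lambda_X$ is abelian.
\end{proof}

\begin{propn}\label{algebra}
The group $\Gamma$ is (locally finite)-by-metabelian, hence elementary amenable. It is residually finite.
\end{propn}
\begin{proof}
The quotient $L_\infty\rtimes B$ is the restricted wreath product of $\Z^{2d}$ by $\Z^{d+1}$. It is metabelian, and it is residually finite by \cite{Gru}. An element of the kernel of $\Gamma\to L_\infty\rtimes B$ lies in $[\Lambda_X,\Lambda_X]$ for some finite $X$. Only finitely many pairs in $I$ have a given first coordinate, so by Lemma \ref{delay} the kernel is contained in the locally finite group $\bigoplus_{\nu\in J}L_\nu$. Each nontrivial element of the kernel survives in one of the finite groups $G_\nu$.
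\end{proof}

\section{Controlling F\o lner functions in sparse wreath products}

Let $\Gamma$ be as in Definition \ref{group}. For $\nu=(m,N)\in J$, put $\omega_\nu=mND_\nu\log m$. By (\ref{qsize}),
\begin{equation}\label{Lsize}
\log|L_\nu|=4mND_\nu\log q\leq C\omega_\nu .
\end{equation}
We shall see that the factors which matter for $\F_{\Gamma,p}$ at scale $n$ are those indexed by
\[
J_p(n)=\{(m,N)\in J : m\leq n,\ N\leq n^p\}.
\]

\subsection{Lower bounds}

In this Subsection we fix $\nu=(m,N)\in J$ and omit it from the notation. A \emph{site} is a pair $\iota=(k,y)\in\Z/2N\times\Z/2m$. Let $A_\iota\leq L$ be the copy of $e_k(\mathbb{F}_q)$ in coordinate $y$.

The plan follows Erschler's method for wreath products \cite{Ers}. A set in which every point has many neighbours must be large, so a small set can be dismantled by removing poorly connected points one at a time. What is special here is that a single missing neighbour counts against a whole coordinate.

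\begin{defn}\label{blocked}
Let $w\in\Omega\subseteq L$. A coordinate $y\in\Z/2m$ is \emph{blocked at $w$ in $\Omega$} if at least one of the following holds:
\begin{itemize}
\item[(a)] $|\Omega\cap wA_{(k,y)}|=1$ for some $k$;
\item[(b)] $|\Omega\cap wA_{(k,y)}|\leq m$ for more than $N/2$ values of $k$.
\end{itemize}
\end{defn}

\begin{lem}\label{core}
Let $\Omega\subseteq L$ be nonempty. If fewer than $m$ coordinates are blocked at each of its points, then $|\Omega|\geq m^{mND/2}$.
\end{lem}
\begin{proof}
Fix $w_0\in\Omega$. We build a finite rooted tree. Each vertex carries admissible arrays $(a^y)_{y\in\Z/2m}$ such that the point $w=w_0\cdot(\Pi(a^y))_y$ lies in $\Omega$. At the root all the arrays are zero. Call a coordinate $y$ \emph{finished} if $a^y$ has no zero entry.

A vertex is a leaf if every unfinished coordinate is blocked at its point $w$. Otherwise choose a coordinate $y$ which is unfinished and not blocked. Let $r$ be the first row of $a^y$ containing a zero, and choose $k$ with $a^y_{r,k}=0$. If this row has more than $N/2$ zeros, we choose $k$ so that $|\Omega\cap wA_{(k,y)}|>m$, which is possible because (b) fails.

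The factors of $B_r$ commute, and all later rows of $a^y$ vanish. So replacing $a^y_{r,k}$ by a nonzero $z\in\mathbb{F}_q$ keeps the array admissible, and multiplies $w$ on the right by $e_k(z)$ in coordinate $y$. We give the vertex one child for each $z\neq 0$ such that the new point lies in $\Omega$. There is at least one child, because (a) fails. There are at least $m$ children if the row had more than $N/2$ zeros.

At a leaf, more than $m$ coordinates are finished. Each of them has $D$ rows, and the first $N/2$ entries filled in each row were filled at vertices with at least $m$ children. A uniformly random descent from the root therefore reaches any given leaf with probability at most $m^{-mND/2}$. Hence there are at least $m^{mND/2}$ leaves.

A nonzero entry is never changed, so distinct leaves carry distinct families of arrays. By Lemma \ref{inject}, they give distinct points of $\Omega$.
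\end{proof}

\begin{propn}\label{gap}
There are $C_1\geq 1$ and $m_0$, depending only on $p_0$, with the following property. If $m\geq m_0$ and $u:G\to\R$ has $|\supp u|<m^{mND/2}$, then
\[
\|u\|_p^p\leq C_1(N+m^p)\,\E_p(u).
\]
\end{propn}
\begin{proof}
Write $u(w,x,y)$ for the value of $u$ at $w\cdot(x,y)$, where $w\in L$, $x\in\Z/N$ and $y\in\Z/2m$. Let $\Omega$ be the set of $w$ for which $u(w,\cdot,\cdot)$ is not identically zero. No nonempty subset of $\Omega$ satisfies the hypothesis of Lemma \ref{core}. We can therefore list $\Omega$ as $w_1,w_2,\ldots$ so that at least $m$ coordinates are blocked at $w_j$ in $\Omega_j=\{w_j,w_{j+1},\ldots\}$. Let $Y(w_j)$ be the set of these coordinates, and put
\[
\delta_\iota(w_j)=|\Omega_j\cap w_jA_\iota| .
\]
The function $\delta_\iota$ is injective on the intersection of $\Omega$ with any left coset of $A_\iota$. So each such coset has at most one point with $\delta_\iota=1$, and at most $m$ points with $\delta_\iota\leq m$.

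\emph{Step 1: the generators $\hat g(\varepsilon_i)$ and $\hat h(\varepsilon_i)$.} To each site $\iota$ attach a point $b_\iota\in\Z/N\times\Z/2m$, by
\[
b_{(2x,y)}=(x,y),\qquad b_{(2x+1,y)}=(x,y-m).
\]
The map $\iota\mapsto b_\iota$ is two-to-one. Let $\iota=(k,y)$, and let $Q$ be a left coset of $A_\iota$. By (\ref{images}), the set $Q\cdot b_\iota\subseteq G$ is a copy of $(\Z/\ell)^d$, in which adding $\varepsilon_i$ is right multiplication by $g(\varepsilon_i)$ if $k$ is even, and by $h(\varepsilon_i)$ if $k$ is odd. Apply Lemma \ref{osc} to this torus, comparing the largest value of $|u|^p$ with the smallest, which is at most the mean. Different pairs $(\iota,Q)$ use different terms of $\E_p(u)$. Summing over them gives
\[
\sum_\iota\sum_{Q\in L/A_\iota}\max_{w\in Q}|u(w,b_\iota)|^p\leq CZ,\qquad\text{where } Z=\E_p(u)+q^{-1}\|u\|_p^p .
\]
For $w\in\Omega$ and $y\in\Z/2m$, let $H(w,y)$ be the sum of $|u(w,b_\iota)|^p$ over the sites $\iota=(k,y)$ with $\delta_\iota(w)=1$. Let $H'(w,y)$ be the same sum over those with $\delta_\iota(w)\leq m$. Then
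\begin{equation}\label{holes}
\sum_{w,y}H(w,y)\leq CZ,\qquad \sum_{w,y}H'(w,y)\leq CmZ .
\end{equation}

\emph{Step 2: the generators of $\Z^d$.} Fix $w\in\Omega$, and put
\[
U(y)=\Big(\sum_x|u(w,x,y)|^p\Big)^{1/p},\qquad
E(w,y)=\sum_{x}\sum_{i=1}^d|u(w,x+\pi_N(\varepsilon_i),y)-u(w,x,y)|^p .
\]
Let $U_*=\min_yU(y)$. Lemma \ref{osc}, applied to $\Z/N$, gives $U(y)^p\leq CN\big(|u(w,x,y)|^p+E(w,y)\big)$ for all $x$ and $y$. Hence every site $\iota=(k,y)$ satisfies
\[
U_*^p\leq CN\big(|u(w,b_\iota)|^p+E(w,y)+E(w,y-m)\big).
\]
Let $y\in Y(w)$. In case (a) of Definition \ref{blocked}, use this inequality at a site with $\delta_\iota(w)=1$. In case (b), average it over the more than $N/2$ sites with $\delta_\iota(w)\leq m$. In both cases,
\[
U_*^p\leq C\big(NH(w,y)+H'(w,y)+NE(w,y)+NE(w,y-m)\big).
\]
Since $|Y(w)|\geq m$, we obtain
\begin{equation}\label{minimum}
mU_*^p\leq C\sum_y\big(NH(w,y)+H'(w,y)+NE(w,y)\big).
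\end{equation}

\emph{Step 3: the last generator of $B$.} By H\"older's inequality on the cycle $\Z/2m$, and then the triangle inequality in $\ell^p$,
\begin{align*}
\sum_yU(y)^p&\leq CmU_*^p+Cm^p\sum_y|U(y+1)-U(y)|^p\\
&\leq CmU_*^p+Cm^p\sum_{x,y}|u(w,x,y+1)-u(w,x,y)|^p .
\end{align*}
Insert (\ref{minimum}), sum over $w\in\Omega$, and use (\ref{holes}). The result is
\[
\|u\|_p^p\leq C(N+m^p)\,\E_p(u)+C\,\frac{N+m}{q}\,\|u\|_p^p .
\]
By (\ref{qsize}), $(N+m)/q\leq 2m^{-d}$. For large $m$ the last term is therefore at most $\|u\|_p^p/2$, and we absorb it into the left-hand side.
\end{proof}

\begin{coroll}\label{lower}
If $\nu=(m,N)\in J_p(n)$ and $m\geq m_0$, then $\log\F_{\Gamma,p}(3C_1n)\geq\omega_\nu/2$.
\end{coroll}
\begin{proof}
Let $u\neq 0$ be finitely supported, with $\E_p(u)\leq(3C_1n)^{-p}\|u\|_p^p$. Let $\bar u:G_\nu\to\R$ be given by Lemma \ref{push}. Since $N+m^p\leq 2n^p$, the function $\bar u$ violates the conclusion of Proposition \ref{gap}. Thus $|\supp u|\geq|\supp\bar u|\geq\exp(\omega_\nu/2)$.
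\end{proof}

\subsection{Upper bounds}

A single test function can avoid all the factors outside $J_p(n)$ at once. It avoids those with $m>n$ by Lemma \ref{delay}, and the others by Lemma \ref{collapse}.

\begin{propn}\label{upper}
For all sufficiently large integers $n$,
\[
\log\F_{\Gamma,p}(cn)\leq Cn^{2p_0+2}+C\sum_{\nu\in J_p(n)}\omega_\nu .
\]
\end{propn}
\begin{proof}
Let $O$ be the set of $x\in\{0,\ldots,n\}^d$ such that $\pi_N(x)=0$ for some power $N$ of $2^d$ with $n^p<N\leq n^d$. For each such $N$, the cube $\{0,\ldots,n\}^d$ is covered by at most $(2n)^d/N$ cubes of side $N^{1/d}$, and each of these contains exactly one zero of $\pi_N$. Summing over $N$ gives $|O|\leq Cn^{d-p}$. Let
\[
X=\big(\{0,\ldots,n\}^d\setminus O\big)\times\{0,\ldots,n\},\qquad \Lambda=\Lambda_X,\qquad K=[\Lambda,\Lambda].
\]
Then $\Lambda/K$ is free abelian on the $2d|X|$ given generators of $\Lambda$.

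We first bound $|K|$. The image of $K$ in $L_\infty$ is trivial. For $\nu=(m,N)\in J$ there are three cases.
\begin{itemize}
\item[(i)] If $m>n$, the image of $K$ in $L_\nu$ is trivial, by Lemma \ref{delay}.
\item[(ii)] If $m\leq n$ and $N>n^p$, then $N\leq m^{p_0}\leq n^d$, so $\pi_N(x)\neq 0$ for all $(x,y)\in X$. By (\ref{images}) and Lemma \ref{collapse}, the image of $\Lambda$ in $L_\nu$ has order at most $q^{4mN^2}$.
\item[(iii)] If $\nu\in J_p(n)$, we bound the image by the whole of $L_\nu$ and use (\ref{Lsize}).
\end{itemize}
Since $m$ and $N$ run over powers of $2$, the sum of $4mN^2\log q$ over case (ii) is at most $Cn^{2p_0+1}\log n$. Hence
\begin{equation}\label{Ksize}
\log|K|\leq Cn^{2p_0+2}+C\sum_{\nu\in J_p(n)}\omega_\nu .
\end{equation}

Define $\tau:\Z\to\R$ by $\tau(j)=\max(0,\min(j,n-j))$. It satisfies $\|\tau\|_p^p\geq cn^{p+1}$, and so
\begin{equation}\label{tent}
\|\tau(\cdot+1)-\tau\|_p\leq Cn^{-1}\|\tau\|_p .
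\end{equation}
For $w\in\Lambda$, let $\Phi(w)$ be the product of the values of $\tau$ at the $2d|X|$ coordinates of $wK$. For $b\in B$, let $\phi_0(b)$ be the product of the values of $\tau$ at the $d+1$ coordinates of $b$. Let $\phi=\phi_0\mathbf{1}_X$.

The function $\phi_0-\phi$ is supported on at most $Cn^{d+1-p}$ points, and $\max\phi_0^p\leq Cn^{-d-1}\|\phi_0\|_p^p$. Therefore $\|\phi_0-\phi\|_p\leq Cn^{-1}\|\phi_0\|_p$. Together with (\ref{tent}), this shows that for large $n$ we have $\phi\neq 0$ and
\begin{equation}\label{cursor}
\|\phi(\cdot+t)-\phi\|_p\leq Cn^{-1}\|\phi\|_p
\end{equation}
for each standard basis vector $t$ of $B$.

Put $u(wb)=\Phi(w)\phi(b)$ for $w\in\Lambda$ and $b\in B$, and let $u$ vanish on the rest of $\Gamma$. By (\ref{cursor}), each generator of $B$ contributes at most $Cn^{-p}\|u\|_p^p$ to $\E_p(u)$. Right multiplication by $\hat g(\varepsilon_i)$ sends $wb$ to $w\hat g_b(\varepsilon_i)b$. If $b\notin X$, then $u$ vanishes at both points. If $b\in X$, this multiplication preserves $\Lambda b$ and adds $1$ to one coordinate of $wK$. By (\ref{tent}), $\hat g(\varepsilon_i)$ also contributes at most $Cn^{-p}\|u\|_p^p$, and the same holds for $\hat h(\varepsilon_i)$. Thus $\E_p(u)\leq(cn)^{-p}\|u\|_p^p$.

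Finally $|\supp u|\leq|X|\,n^{2d|X|}\,|K|$, where $|X|\leq(n+1)^{d+1}$ and $d+2\leq 2p_0+2$. The claim follows from (\ref{Ksize}).
\end{proof}

\subsection{Groups of prescribed F\o lner functions}

It remains to choose $J$ and $(D_\nu)$. From now on constants may also depend on $M$.

\begin{thm}\label{main}
Let $(f_p)_{1\leq p\leq p_0}$ satisfy the hypotheses of Theorem \ref{intro-main}. Then some finitely generated, residually finite, elementary amenable group $\Gamma$ satisfies $\F_{\Gamma,p}\approx\exp f_p$ for every $p\in[1,p_0]$.
\end{thm}
\begin{proof}
For all $p,p'\in[1,p_0]$ and $n,n'\geq 1$, hypothesis (i) gives
\begin{equation}\label{monotone}
n\leq n'\ \text{ and }\ n^p\leq(n')^{p'}\quad\Longrightarrow\quad f_p(n)\leq f_{p'}(n').
\end{equation}
Indeed, $f_p(n)\leq f_{p'}(n)$ if $p\leq p'$, and $f_p(n)\leq f_{p'}(n^{p/p'})$ if $p>p'$.

For $\nu=(m,N)\in I$, put $\psi(\nu)=f_{\log N/\log m}(m)$, and call $\lfloor\log_2\psi(\nu)\rfloor$ the \emph{level} of $\nu$. Order $I$ coordinatewise. Let $J$ consist of the pairs which are minimal among the pairs of their own level, and set
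\[
D_\nu=\Big\lceil\frac{\psi(\nu)}{mN\log m}\Big\rceil .
\]
Since $\psi(\nu)\geq f_1(m)\geq m^{2p_0+2}\geq mN\log m$, we have $\psi(\nu)\leq\omega_\nu\leq 2\psi(\nu)$. Let $\Gamma$ be the periodic sparse wreath product with these data. It has the stated algebraic properties by Proposition \ref{algebra}. Fix $p$, and let $n$ be a large integer.

For the lower bound, let $m$ be the largest power of $2^d$ not exceeding $n$, and let $N$ be the largest power of $2^d$ not exceeding $m^p$. Then $(m,N)\in I$, $m\geq 4^{-d}n$ and $N\geq(4^{-d}n)^p$. By (\ref{monotone}), $\psi(m,N)\geq f_p(4^{-d}n)$. Choose $\nu\in J$ of the same level as $(m,N)$, with $\nu\leq(m,N)$. Then $\nu\in J_p(n)$ and $\psi(\nu)\geq f_p(4^{-d}n)/2$. This quantity tends to infinity with $n$, so the first coordinate of $\nu$ is at least $m_0$ once $n$ is large. Corollary \ref{lower} yields
\begin{equation}\label{finallower}
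\log\F_{\Gamma,p}(3C_1n)\geq f_p(4^{-d}n)/4 .
\end{equation}

For the upper bound, let $k=\lfloor\log_2f_p(n)\rfloor$. By (\ref{monotone}), each $\nu=(m,N)\in J_p(n)$ has level $k-j$ for some $j\geq 0$. Put $n_j=n/M^{j+1}$. If both $m\leq n_j$ and $N\leq n_j^p$, then (\ref{monotone}) and hypothesis (ii) give
\[
2^{k-j}\leq\psi(\nu)\leq f_p(n_j)\leq 2^{-j-1}f_p(n)<2^{k-j},
\]
which is absurd. So $m\in(n_j,n]$ or $N\in(n_j^p,n^p]$. Each of these intervals contains at most $C(j+1)$ powers of $2$. Distinct members of $J$ of the same level are incomparable, so they differ in both coordinates. Hence $J_p(n)$ has at most $C(j+1)$ members of level $k-j$, and
\[
\sum_{\nu\in J_p(n)}\omega_\nu\leq C\sum_{j\geq 0}(j+1)2^{k-j}\leq Cf_p(n).
\]
Since $n^{2p_0+2}\leq f_p(n)$, Proposition \ref{upper} gives
\begin{equation}\label{finalupper}
\log\F_{\Gamma,p}(cn)\leq Cf_p(n).
\end{equation}
By hypothesis (ii), the constant factors outside $f_p$ in (\ref{finallower}) and (\ref{finalupper}) can be absorbed into its argument. Therefore $\F_{\Gamma,p}\approx\exp f_p$.
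\end{proof}

Theorems \ref{intro-exponents} and \ref{intro-return} follow quickly. In both, the groups obtained are residually finite and elementary amenable.

\begin{thm}\label{exponents}
Let $\alpha:[1,p_0]\to[2p_0+2,\infty)$. There is a finitely generated group $\Gamma$ with $\F_{\Gamma,p}(n)\approx\exp(n^{\alpha(p)})$ for all $p\in[1,p_0]$ if and only if $\alpha(p)$ is nondecreasing and $\alpha(p)/p$ is nonincreasing.
\end{thm}
\begin{proof}
The two conditions say that $\alpha(p)\leq\alpha(p')\leq\alpha(p)p'/p$ whenever $p\leq p'$. They are necessary by Proposition \ref{mazur}. If they hold, Theorem \ref{main} applies to $f_p(n)=n^{\alpha(p)}$, with $M=2$.
\end{proof}

\begin{thm}\label{return}
Let $\alpha\geq 6$ and $\gamma>0$. There is a finitely generated group $\Gamma$ with $\F_{\Gamma,1}(n)\approx\exp(n^\alpha)$ and $-\log\rho_\Gamma(n)\approx n^\gamma$ if and only if $\alpha/(\alpha+2)\leq\gamma\leq\alpha/(\alpha+1)$.
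\end{thm}
\begin{proof}
If $\F_{\Gamma,1}(n)\approx\exp(n^\alpha)$, then $\exp(n^\alpha)\preceq\F_{\Gamma,2}(n)\preceq\exp(n^{2\alpha})$ by Proposition \ref{mazur}. Theorem \ref{heat} then gives the bounds on $\gamma$.

Conversely, these bounds say that $\beta=2\gamma/(1-\gamma)$ lies in $[\alpha,2\alpha]$. Apply Theorem \ref{exponents}, with $p_0=2$, to the function $p\mapsto\min(p\alpha,\beta)$. We obtain a group with $\F_{\Gamma,1}(n)\approx\exp(n^\alpha)$ and $\F_{\Gamma,2}(n)\approx\exp(n^\beta)$. By Theorem \ref{heat}, $-\log\rho_\Gamma(n)\approx n^{\beta/(\beta+2)}=n^\gamma$.
\end{proof}

\begin{ex}
The pairs $(\alpha,\gamma)=(6,3/4)$, $(6,6/7)$ and $(12,6/7)$ all occur. The first two groups have equivalent F\o lner functions and inequivalent return probabilities. The last two have equivalent return probabilities and inequivalent F\o lner functions.
\end{ex}

\begin{ex}
The choice $\alpha(p)=(2p_0+2)p$ gives a group with $\F_{\Gamma,p}(n)\approx\F_{\Gamma,1}(n^p)$ for all $p\in[1,p_0]$. On this range the functions $\F_{\Gamma,p}$ are pairwise inequivalent, and the second inequality in (\ref{cheeger}) is always an equivalence.
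\end{ex}

\end{document}
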